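\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Haag duality for translation invariant gapped ground states\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every translation invariant gapped ground state of a two-dimensional quantum spin system with finite range interactions satisfies approximate Haag duality. For each apex and each axis, exact Haag duality holds for all but countably many cones. Nothing is assumed about frustration freeness, entanglement, or the phase of the state. Known examples show that translation invariance cannot be omitted and that exceptional cones do occur.

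As an application, the superselection sectors of every such state form a braided $C^*$-tensor category.
\end{abstract}

\section{Introduction}
The anyons of a two-dimensional spin system can be described as superselection sectors, following Doplicher, Haag and Roberts~\cite{DHR}. This description rests on a property of the ground state representation $\pi$. For a region $\Lambda$, let $\mc R_\Lambda=\pi(\mc A(\Lambda))''$ be the von Neumann algebra generated by the observables in $\Lambda$. Locality gives $\mc R_\Lambda\subset\mc R_{\Lambda^c}'$, and \emph{Haag duality} holds for $\Lambda$ if the two algebras are equal. The regions that matter are cones. Ogata~\cite{Ogata} introduced a weaker property, \emph{approximate Haag duality}, which suffices for the sector theory and is stable within a phase. By~\cite[Theorem 2.5]{Almost} it is equivalent to the inclusions $\mc R_{\Lambda^c}'\subset\mc R_{\Lambda_\eps}$, where $\Lambda$ is any cone and $\Lambda_\eps$ is $\Lambda$ widened by any angle $\eps>0$.

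Haag duality for cones was proved for the toric code by Naaijkens~\cite{Naa}, and for Kitaev's quantum double model~\cite{Kit03} with a finite abelian group by Fiedler and Naaijkens~\cite{FN}. Ogata, P\'erez-Garc\'ia and Ruiz-de-Alarc\'on~\cite{OPR} treated renormalisation fixed points that include all quantum double and Levin--Wen models; see also~\cite{NPW}. Kato and Ogata~\cite{KO} derived it from the entanglement bootstrap axioms of~\cite{SKK}. Liu and van Luijk~\cite{LvL} characterised it by the vanishing of a conditional mutual information, and deduced it from a strict form of the area law. These results use either an exactly solvable structure or a hypothesis on entropies that does not follow from a spectral gap. There are also two negative results. Wallick and Wilming~\cite{WW} showed that a state with a single non-abelian anyon violates even approximate Haag duality. And in the cluster state, which is translation invariant, exact duality fails for cones with a diagonal boundary ray~\cite{Almost}.

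Here we prove the general statement that these two examples leave open. Let $\omega$ be any gapped ground state of a finite range interaction on $\mb Z^2$ that is invariant under a finite index group of translations. We show in Theorem~\ref{thm:main} that $\omega$ satisfies approximate Haag duality, and that for each apex and axis exact duality holds for all but countably many opening angles. In particular, $\omega$ need not lie in the phase of a solvable model.

The proof verifies the criterion of~\cite{LvL}. We move the apex of a cone through a square of size $L$, keeping fixed the two points where its boundary leaves the square. If duality failed for a set of cones of positive measure, each of the roughly $L$ steps would add a fixed amount to a monotone entropic quantity. We show that the total change of this quantity is $o(L)$ on average. For this we need that a rectangle shares little information with the outside of a thin collar around it. We obtain such a bound by averaging the imaginary time evolution over complex coupling constants. The couplings are chosen so that they nearly vanish along two slowly moving curves, across which the evolution then factorises.

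Our entropy estimates are close to the recent proof of the two-dimensional area law by OpenAI~\cite{OAI}. That theorem concerns unique ground states of finite systems, so it does not apply directly to our states, and we do not use it. We do use several of its ideas. Lemma~\ref{lem:positive} and Section~\ref{sec:first} are infinite volume versions of its positive constraints and its initial box estimate, and are included with proofs for completeness. Collar estimates, and their use to improve the entropy exponent, appear there too, with a proof by Schur--Weyl duality and operator means. The factorisation in Section~\ref{sec:factor}, which replaces that proof and handles collars of width $L^{1/2+\eps}$, and the argument for cones in Section~\ref{sec:haag} are the new parts.

The paper is organised as follows. Section~\ref{sec:setting} describes the setting. In Section~\ref{sec:first} we bound the entropy of rectangles by a power of their size smaller than two, and in Section~\ref{sec:collar} we prove the collar estimate. The main theorem is proved in Section~\ref{sec:haag}. The last two sections discuss the sector theory and the limits of the result.

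\section{Gapped ground states}\label{sec:setting}
We work on $\Gamma=\mb Z^2$ and measure distances in the maximum norm. For $X\subset\Gamma$, let $X^{+r}$ be the set of sites within distance $r$ of $X$, and put $B_r(x)=\{x\}^{+r}$. Each site carries a copy of $\mb C^d$. We write $\mc A(X)$ for the $C^*$-algebra of observables in $X$, $\mc A=\mc A(\Gamma)$, and $\mc A_{\rm loc}$ for the local observables. An interaction is a uniformly bounded family of self-adjoint elements $h_x\in\mc A(B_{r_0}(x))$, where $r_0\ge1$ is an integer. It generates a dynamics $\tau_t$.

\begin{definition}
A state $\omega$ is a \emph{gapped ground state} if there is $\gamma>0$ with
\[
\sum_x\omega(A^*[h_x,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big),\qquad A\in\mc A_{\rm loc}.
\]
It is \emph{periodic} if it is invariant under a finite index subgroup of the translations.
\end{definition}

Fix a gapped ground state $\omega$ with GNS triple $(\pi,\mc H,\Omega)$. We omit $\pi$ from the notation. The dynamics is implemented by a Hamiltonian $H$ with $HA\Omega=\sum_x[h_x,A]\Omega$ on the core $\mc A_{\rm loc}\Omega$. The definition says that $H\ge\gamma(I-P_\Omega)$, where $P_\Omega$ projects onto $\mb C\Omega$. Since $e^{itH}\in\pi(\mc A)''$~\cite[Proposition 5.3.19]{BR}, the commutant of $\pi(\mc A)$ preserves $\mb C\Omega$, so $\omega$ is pure. Hence for finite $X$ we have $\mc H=\mc H_X\otimes\mc H_{X^c}$, where $\mc H_X=(\mb C^d)^{\otimes X}$ and $\mc R_{X^c}$ consists of all bounded operators on $\mc H_{X^c}$.

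Periodicity is not needed until Lemma~\ref{lem:ae}. Positive constants $c,C$ may change from line to line. They depend only on $d$, $r_0$, $\sup_x\|h_x\|$, $\gamma$, and on exponents that have been fixed, unless we say otherwise.

\subsection{Entropies}
We write $S(X)$ for the von Neumann entropy of the marginal of $\Omega$ on $X$, and add a subscript when another vector is meant. For finite $X$ we have $S(X^c)=S(X)$. Juxtaposition denotes disjoint union, and
\begin{gather*}
S(X|Y)=S(XY)-S(Y),\qquad I(X:Y)=S(X)-S(X|Y),\\
I(X:Z|Y)=S(X|Y)-S(X|YZ).
\end{gather*}
Since $\Omega$ has finite Schmidt rank across the boundary of a finite set, the following finite dimensional facts apply.
\begin{enumerate}[(E1)]
\item Strong subadditivity~\cite{LRu}: $S(X|YZ)\le S(X|Y)$ and $S(X|Y)+S(X|Z)\ge0$. Also $|S(X|Y)|\le S(X)$.
\item Continuity~\cite{Winter}: if two unit vectors are at distance $\eps$, their values of $S(X)$, and of $I(X:Y)$, differ by at most $4\eps\log\dim\mc H_X+3$.
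\item If a density matrix satisfies $\rho_{XY}\le\lambda\,\sigma_X\otimes\sigma_Y$ with $\sigma_X,\sigma_Y\ge0$ of trace at most one, then $I(X:Y)\le\log\lambda$.
\item Recovery~\cite{FR}: for each density matrix $\rho_{XYZ}$ there is a channel $\Phi$ from $Y$ to $YZ$ with $\|(\mathrm{id}_X\otimes\Phi)(\rho_{XY})-\rho_{XYZ}\|_1\le2\sqrt{I(X:Z|Y)}$.
\end{enumerate}

\subsection{Positive constraints}
The interaction may be frustrated. It can, however, be replaced by positive quasi-local terms that annihilate $\Omega$. The filtering below is due to Kitaev~\cite[Appendix D]{Kit06}, and the passage to absolute values is from~\cite{OAI}.

\begin{lemma}\label{lem:positive}
There are $\gamma_0>0$, $k_x\in\mc A$ and $k_{x,r}\in\mc A(B_r(x))$, for $x\in\Gamma$ and $r\in\mb N$, with $0\le k_x,k_{x,r}\le I$, $k_x\Omega=0$, $\|k_x-k_{x,r}\|\le Ce^{-c\sqrt r}$, and
\[
\gamma_0\|(I-P_\Omega)\psi\|^2\le\sum_x\langle\psi,k_x\psi\rangle<\infty,\qquad\psi\in\mc A_{\rm loc}\Omega.
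\]
\end{lemma}
\begin{proof}
Choose a real function $f$ with $\int f=1$ and $|f(t)|\le Ce^{-c\sqrt{|t|}}$ whose Fourier transform is supported in $(-\gamma,\gamma)$. Put $g_x=\int f(t)\tau_t(h_x)\,dt-\omega(h_x)$. The gap gives $\int f(t)e^{itH}dt=P_\Omega$, so $g_x\Omega=0$.

By the Lieb--Robinson bound~\cite{LRo}, for $|t|\le cr$ the operator $\tau_t(h_x)$ is within $Ce^{-cr}$ of its tracial conditional expectation onto $\mc A(B_r(x))$. Hence $g_x$ is within $Ce^{-c\sqrt r}$ of its conditional expectation $g_{x,r}$. The same bound shows, for local $A$, that $\sum_x\|[\tau_t(h_x),A]\|$ grows at most polynomially in $t$, and that the generator of the dynamics acts on $\tau_{-t}(A)$ as $i\sum_x[h_x,\cdot\,]$. The generator commutes with $\tau_t$, so $\sum_x[\tau_t(h_x),A]=\sum_x[h_x,A]$. Integrating against $f$ gives
\[
\sum_x\langle A\Omega,g_xA\Omega\rangle=\sum_x\langle A\Omega,[g_x,A]\Omega\rangle=\langle A\Omega,HA\Omega\rangle.
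\]
Take $\kappa>\sup_x\|g_x\|$ and set $k_x=|g_x|/\kappa$, $k_{x,r}=|g_{x,r}|/\kappa$ and $\gamma_0=\gamma/\kappa$. The lower bound follows from $|g_x|\ge g_x$. The approximation follows from $\||a|-|b|\|^2\le\|a^2-b^2\|$ for self-adjoint $a,b$. The sum is finite because $k_xA\Omega=[k_x,A]\Omega$.
\end{proof}

\section{A first bound on the entropy}\label{sec:first}
Let $s(L)$ be the supremum of $S(X)$ over all lattice rectangles $X$ with at most $L$ sites along each side. Trivially $s(L)\le L^2\log d$. In this section we lower the exponent, following~\cite[Section 3]{OAI}. We write $\partial X$ for the set of $x$ such that $B_{r_0}(x)$ meets both $X$ and $X^c$. For part (b) of the next lemma see also~\cite{AHS}.

\begin{lemma}\label{lem:second}
Let $X$ be finite.
\begin{enumerate}[(a)]
\item Let $v$ be a unit vector with marginal $\rho$ on $X$. Let $T$ be a positive multiple of $(\rho+\eps)^{a/2}$, where $\eps>0$ and $0<a\le1$. Then $|\re\langle v,Th_xT^{-1}v\rangle-\langle v,h_xv\rangle|$ is zero for $x\notin\partial X$, and at most $Ca^2$ for $x\in\partial X$.
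\item The eigenvalues $p_i$ of the marginal of $\Omega$ on $X$ satisfy
\[
\textstyle\sum_ip_i\big(\log p_i+S(X)\big)^2\le C|\partial X|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $v=\sum_i\sqrt{p_i}\,e_i\otimes f_i$, with $(e_i)$ an orthonormal basis of $\mc H_X$ and $(f_i)$ orthonormal. The real symmetric matrix $h_{ij}=\re\langle e_i\otimes f_i,h_x\,e_j\otimes f_j\rangle$ is diagonal if $x\notin\partial X$. In general $h_x$ is a sum of boundedly many bounded products $A\otimes B$, so $\sum_j|h_{ij}|\le C$ by the Cauchy--Schwarz inequality. Summing over pairs with $p_ip_j>0$, and writing $l_{ij}=\log(p_i/p_j)$, we get
\begin{equation}\label{eq:cosh}
\sum_{i,j}\sqrt{p_ip_j}\,|h_{ij}|\big(\cosh(l_{ij}/2)-1\big)\le\sum_{i,j}\frac{p_i+p_j}2|h_{ij}|\le C.
\end{equation}

If $Te_i=t_ie_i$, the difference in (a) is $\sum_{i,j}\sqrt{p_ip_j}\,h_{ij}(\cosh\log(t_i/t_j)-1)$. Now use \eqref{eq:cosh} together with $|\log(t_i/t_j)|\le a|l_{ij}|/2$ and $\cosh(au)-1\le a^2(\cosh u-1)$.

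For (b), take $v=\Omega$ and let $A$ be $\log\rho$ on the support of $\rho$ and zero on its kernel. Then
$\re\omega(A[h_x,A])=-\frac12\sum_{i,j}\sqrt{p_ip_j}\,h_{ij}l_{ij}^2$.
This vanishes for $x\notin\partial X$, and is bounded by \eqref{eq:cosh} otherwise. The gap inequality for $A$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:discount}
There is an integer $M_0$ such that every square $X_0$ of side $\ell$ satisfies
\[
S(X_0\,|\,X_0^{+M_0\ell}\setminus X_0)\le\tfrac12S(X_0)+C\ell.
\]
\end{lemma}
\begin{proof}
Let $M_0=2r_0M_1$, with an integer $M_1$ to be chosen, and put $m=M_1\ell$ and $X_j=X_0^{+2r_0j}$. Then $|\partial X_j|\le C(\ell+j)$, and a ball of radius $r_0$ that meets $X_j$ lies in $X_{j+1}$. Let $a_j=\kappa/(\ell+j)$, with $\kappa$ determined by $\sum_{j=1}^ma_j=2$. As $M_1\to\infty$ we have $\kappa\to0$, uniformly in $\ell$, so we may assume $\kappa\le1$. Note that $\sum_ja_j^2|\partial X_j|\le C\kappa$, with $C$ independent of $M_1$. For $1\le n\le m$ define
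\[
N_n=\max\|T\Omega\|^2,\qquad T=T_n\cdots T_1,\qquad T_j=\sigma_j^{a_j/2},
\]
where $\sigma_j$ runs over the density matrices on $X_j$, and put $N_0=1$. We bound $N_m$ from above and from below.

\emph{Step 1.} We claim that there is a maximiser for which the unit vector $v=T\Omega/\|T\Omega\|$ has marginal $\sigma_n$ on $X_n$ and energy $\langle v,Hv\rangle\le C\kappa$.

First maximise $\log\|T\Omega\|^2+\eps\sum_ja_j\log\det\sigma_j$, for $\eps>0$. The maximum is attained at invertible $\sigma_j$. Let $\rho_j$ be the marginal of $v$ on $X_j$, and suppose we know that $T_i$ commutes with $\rho_i$ for all $i>j$. Removing the factors one at a time from the outside, we find
\begin{equation}\label{eq:peel}
\langle v,T_n\cdots T_{j+1}\,A\,T_{j+1}^{-1}\cdots T_n^{-1}v\rangle=\langle v,Av\rangle,\qquad A\in\mc A(X_{j+1}).
\end{equation}
A variation $\dot T_j$ therefore changes $\log\|T\Omega\|^2$ by $2\re\tr(\rho_j\dot T_jT_j^{-1})$. Taking $\dot T_j=i[B,T_j]$ with $B=B^*$ shows that $T_j^{-1}\rho_jT_j$ is self-adjoint. So $\rho_j$ commutes with $T_j^2$, and hence with $T_j$. Varying the eigenvalues of $\sigma_j$ in a common eigenbasis then shows that $\sigma_j$ is proportional to $\rho_j+\eps$. By downward induction this holds for all $j$.

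Next, $Hv=\sum_x(h_x-Th_xT^{-1})v$. If $j$ is the least index in $\{1,\dots,n\}$ for which $X_j$ meets $B_{r_0}(x)$, then \eqref{eq:peel} gives $\langle v,Th_xT^{-1}v\rangle=\langle v,T_jh_xT_j^{-1}v\rangle$. If there is no such index, $T$ commutes with $h_x$. Lemma~\ref{lem:second}(a) now yields $\langle v,Hv\rangle\le C\sum_ja_j^2|\partial X_j|\le C\kappa$. All these vectors lie in the finite dimensional space $\mc A(X_n)\Omega$, and a limit point as $\eps\to0$ is a maximiser for $N_n$. This proves the claim. We fix $M_1$ so large that the gap forces $|\langle v,\Omega\rangle|^2\ge15/16$.

\emph{Step 2.} Let $S=S(X_n)$. By Lemma~\ref{lem:second}(b) and Chebyshev's inequality there is $u\le C\sqrt{\ell+n}$ such that the eigenvalues of the marginal of $\Omega$ on $X_n$ that exceed $e^{u-S}$ sum to at most $1/100$. Let $\Pi$ be the spectral projection of $\sigma_n$ for the eigenvalues above $100e^{u-S}$. Its rank is at most $e^{S-u}/100$, so $\omega(\Pi)\le1/50$. Therefore $\tr\sigma_n\Pi\le1/50+1/4<1/2$. Since $a_nu\le C$, it follows that $\tr\sigma_n^{1-a_n}\ge ce^{a_nS}$. Inverting $T_n$ on its support, we obtain
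\[
N_{n-1}\ge\|T_{n-1}\cdots T_1\Omega\|^2\ge N_n\tr\sigma_n^{1-a_n}\ge cN_ne^{a_nS(X_n)}.
\]
Thus $\log N_m\le-\sum_ja_jS(X_j)+Cm$.

\emph{Step 3.} Let $\Pi$ now be a rank one eigenprojection of the marginal of $\Omega$ on $X_0$, with eigenvalue $p>0$. Put $\varphi=\Pi\Omega/\sqrt p$, and let $\sigma_j$ be the marginal of $\varphi$ on $X_j$. Consider the entire function
\[
f(z)=\langle\varphi,\sigma_m^{za_m/2}\cdots\sigma_1^{za_1/2}\varphi\rangle,
\]
where powers vanish on kernels. We have $f(0)=1$, $f'(0)=-\frac12\sum_ja_jS_\varphi(X_j)$, and $|f|\le1$ for $\re z\ge0$.

For $\re z=1$, the $j$-th factor is $U_j\sigma_j^{a_j/2}$ with a unitary $U_j\in\mc A(X_j)$. Moving the unitaries to the left replaces $\sigma_2,\dots,\sigma_m$ by other density matrices on the same regions. Also $\sigma_1^{a_1/2}\varphi=\sigma_1^{a_1/2}\Omega/\sqrt p$. Hence $|f|^2\le N_m/p$ on this line. The three lines theorem gives
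\[
\log N_m\ge\log p-\sum_ja_jS_\varphi(X_j)=\log p-\sum_ja_jS_\varphi(X_j\setminus X_0).
\]
Average over an eigenbasis with weights $p$. By concavity of the entropy, $\log N_m\ge-S(X_0)-\sum_ja_jS(X_j\setminus X_0)$.

Steps 2 and 3 give $\sum_ja_jS(X_0|X_j\setminus X_0)\le S(X_0)+Cm$. By (E1) the left hand side is at least $2S(X_0|X_m\setminus X_0)$.
\end{proof}

\begin{proposition}\label{prop:subvolume}
There is $\alpha_0\in(1,2)$ such that $s(L)\le CL^{\alpha_0}$.
\end{proposition}
\begin{proof}
Let $M=2M_0+2$. Cut a rectangle with sides at most $M\ell$ into cells of side $\ell$, allowing smaller cells in the last row and column. If there are fewer than $M^2$ cells, its entropy is at most $(M^2-1)s(\ell)$. Otherwise it contains $X_0^{+M_0\ell}$ for some full cell $X_0$. We then bound the entropy of $X_0$ conditioned on the other cells by (E1) and Lemma~\ref{lem:discount}. In both cases $s(M\ell)\le(M^2-\frac12)s(\ell)+C\ell$. Iterating gives the claim, with $M^{\alpha_0}=M^2-\frac12$.
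\end{proof}

\section{Mutual information across a collar}\label{sec:collar}
The aim of this section is to show that a rectangle of size $L$ has mutual information $O(\log L)$ with the outside of a collar that is much thinner than $L$. Suppose that
\begin{equation}\label{eq:hyp}
s(L)\le CL^\alpha\ \text{ for all $L$},\qquad 1<\alpha<2,\qquad \alpha/2<\beta<1.
\end{equation}
Let $L$ be large, let $X$ be a rectangle with sides at most $L$, and put
\[
w=\lfloor L^\beta/2\rfloor,\quad r=\lceil(\log L)^3\rceil,\quad P=X^{+w},\quad Y=X^{+2w}\setminus X,\quad Q=(X^{+2w})^c.
\]
The \emph{height} $\hgt(x)$ of a site is its distance to $X$.

\subsection{Reduction to finite dimensions}
Let $Z=X^{+(2w+r)}$. For $x\in Z$ put $G_x=k_{x,r}$. For $x\notin Z$ put $G_x=k_{x,\hgt(x)-2w-1}$, which is supported in $Q$. By Lemma~\ref{lem:positive}, $\sum_x\|k_x-G_x\|\le L^{-10}$ for large $L$.

The space $\mc K=\mc A(Z^{+r})\Omega$ has the form $\mc H_{Z^{+r}}\otimes\mc K_\infty$ with $\mc K_\infty$ finite dimensional. We regard $\mc K_\infty$ as one extra site, which replaces the complement of $Z^{+r}$ and belongs to $Q$. Let $G_\infty$ be the sum of the compressions to $\mc K$ of the $G_x$ with $x\notin Z$. This sum converges by Lemma~\ref{lem:positive}. It is positive and acts on $Q$ only. On $\mc K$ define
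\[
G=G_\infty+\sum_{x\in Z}G_x\ge0.
\]
Then $G$ is within $L^{-10}$ of an operator that annihilates $\Omega$ and dominates $\gamma_0(I-P_\Omega)$. Hence its lowest eigenvalue $E_0$ is simple and lies in $[0,L^{-10}]$, all other eigenvalues exceed $\gamma_0/2$, and it has a unit ground vector $\Omega'$ with
\begin{equation}\label{eq:close}
\|\Omega'-\Omega\|\le CL^{-5}.
\end{equation}

\subsection{Factorisation of the imaginary time evolution}\label{sec:factor}
Hastings~\cite{Has} approximated ground state projections by a product of three operators, acting on $Y$, on $P$ and on $P^c$, with an error that is exponentially small in $w$. We need an error that is small compared with $e^{-S(P)}$, and $S(P)$ is much larger than $w$. The next lemma reaches almost $e^{-w^2}$ by allowing averages of such products. It is essential that the operators on $P$ and on $P^c$ are chosen independently. Attaching auxiliary variables to the terms of a Hamiltonian in order to weaken one cut is reminiscent of~\cite{AKLV}.

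\begin{lemma}\label{lem:factor}
There is a time $t_*$ with $cw^2/r^8\le t_*\le w^2$ such that $e^{-t_*G}$ is a norm limit of operators of the form
\begin{equation}\label{eq:factor}
K=\mb E\big[\,m(\xi)\,m'(\xi')\;B(\xi,\xi')\,A(\xi)\,A'(\xi')\,\big].
\end{equation}
Here $\xi$ and $\xi'$ are independent random variables, $m,m'\ge0$ have expectation at most $2$, and $A$, $A'$, $B$ are contractions acting on $P$, $P^c$, $Y$, respectively.
\end{lemma}
\begin{proof}
Let $q=d^{(2r+1)^2}$ be the dimension of a ball of radius $r$, and put
\[
n=\lceil\log q^2\rceil,\quad b=3rn,\quad\delta=\frac{8\pi b}w,\quad M=\Big\lfloor\frac w{4b}\Big\rfloor,\quad t=\frac1{16e\,\delta\,(4r+1)^2}.
\]
Then $b\le Cr^3$, so $\delta<1$ and $b+r<w/4$ for large $L$, and $t_*=Mt$ has the stated size. For a large integer $N$ let $\eps=t/N$ and
\[
K=\Big(e^{-\eps G_\infty}\prod_{x\in Z}(I-\eps G_x)\Big)^{NM},
\]
with a fixed order of the inner product. By the Lie product formula, $K\to e^{-t_*G}$ as $N\to\infty$. We call the factors $I-\eps G_x$ \emph{gates}. We divide the $NM$ repetitions into $M$ consecutive \emph{slices} of $N$ repetitions each, numbered $s=1,\dots,M$ in the order in which they act.

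We now randomise the gates with $\hgt(x)\le w$, in three steps that preserve the expectation of the product. All the random choices together form $\xi$. The remaining gates are treated in the same way, with $2w+1-\hgt$ in place of $\hgt$, using independent random choices $\xi'$.

\emph{Step 1: complex couplings.} Choose $u$ uniformly in $[w/2,3w/4]$ and put $u_s=u-sb$, so that $w/4\le u_s\le3w/4-b$. In slice $s$ replace the gate at $x$ by
\[
I-\eps(1-\eta)G_x,\qquad\eta=(1-\delta)\exp\big(8\pi i(u_s-\hgt(x))/w\big).
\]
This is a contraction, because $|\eta|\le1$ and $0\le\eps G_x\le I$. The whole product is now a polynomial in $z=e^{8\pi iu/w}$, whose constant term is the product before the replacement. Since $z$ is uniform on the unit circle, the expectation is unchanged.

\emph{Step 2: dilution.} The \emph{strip} of slice $s$ consists of its gates with $|\hgt(x)-u_s|\le b$. For these the phase of $\eta$ is at most $\delta$ in absolute value. Thus $\re(1-\eta)\ge\delta$ and $|1-\eta|\le2\delta$, which implies $1-\eta=2\delta(1-\eta')$ with $|\eta'|\le1$. With $p=2\delta\eps$ we obtain
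\[
I-\eps(1-\eta)G_x=(1-p)\,I+p\,\big(I-(1-\eta')G_x\big).
\]
Independently for each gate in each strip, replace it with probability $p$ by the contraction $I-(1-\eta')G_x$ and call it \emph{active}. Otherwise delete it.

\emph{Step 3: cutting the clusters.} Call two gates of one strip adjacent if their balls $B_r(x)$ intersect. A \emph{cluster} is a connected component of the set of active gates. Consider the $n$ levels $u_s+3ri$, $0\le i<n$. A gate \emph{straddles} a level if its ball contains a site of height at most that level and a site of greater height. Each gate straddles at most one level. So for a cluster of $k$ gates there is a level straddled by at most $\lfloor k/n\rfloor$ of them. Assign the lowest such level to the cluster.

Expand each gate that straddles the level of its cluster in the $q^2$ Weyl operators on its ball. These are products of single site unitaries, and the coefficients have modulus at most one. Replace the gate by one term of this expansion, chosen uniformly and independently. To preserve the expectation, multiply the whole product by $q^2$ for each gate so replaced. Let $m(\xi)$ be the product of these factors $q^2$.

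\emph{The expectation of $m$.} Since $q^2\le e^n$, a cluster of $k$ gates contributes $1$ to $m$ if $k<n$, and at most $e^k$ if $k\ge n$. Fix $u$. The adjacency graph has degree at most $\nu=N(4r+1)^2$, and $4ep\nu=1/2$ by the choice of $t$. Counting spanning trees shows that a given gate lies in at most $(4\nu)^{k-1}$ connected sets of size $k$. Sum over all families of disjoint connected sets $\mc C$ of size at least $n$, and note that all gates in such a family are active with probability $\prod p^{|\mc C|}$. This gives
\[
\mb E[m\,|\,u]\le\prod_{\mc C}\big(1+(ep)^{|\mc C|}\big)\le\exp\Big(MN|Z|\,ep\sum_{k\ge n}2^{-(k-1)}\Big)\le\exp\big(CL^32^{-n}\big),
\]
where we used $Nep\le1$. For large $L$ the right hand side is at most $2$.

\emph{The product form.} Fix $\xi$, $\xi'$ and a slice $s$. Call a site \emph{inner} in either of two cases: it lies in the ball of an active gate of the strip and its height is at most the level of that gate's cluster; or it lies in no such ball and its height is at most $u_s$. This is well defined, since balls of different clusters are disjoint. All sites of height at most $u_s$ are inner, and all inner sites have height at most $u_s+b-3r$.

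Hence gates below the strip act only on inner sites, and gates above it act on no inner site. Each active gate either acts on inner sites only, or acts on no inner site, or has been replaced by a product of single site contractions. The mirror construction defines a set of \emph{outer} sites with the same properties. This set contains $Q$, and so it contains the support of $G_\infty$.

It follows that the slice is a product $B_sA_sA_s'$ of three contractions, acting on the remaining, the inner and the outer sites, respectively. The operator $A_s$ depends only on $\xi$ and acts on $P$. The operator $A_s'$ depends only on $\xi'$ and acts on $P^c$. The operator $B_s$ acts on $Y$, and only at heights greater than $u_s$. For $s'>s$, the operator $A_{s'}$ acts at heights at most $u_{s'}+b\le u_s$, so it commutes with $B_s$. By symmetry so does $A'_{s'}$. The product of all the slices is therefore
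\[
(B_M\cdots B_1)(A_M\cdots A_1)(A_M'\cdots A_1'),
\]
which proves \eqref{eq:factor}.
\end{proof}

\subsection{The collar estimate}
We apply $K$ to a vector that is a product across the boundary of $P$, but is entangled with two auxiliary systems. Auxiliary systems modelled on a part of the Schmidt spectrum are also used in~\cite{OAI}.

\begin{lemma}\label{lem:collar}
Under the assumption \eqref{eq:hyp}, $I(X:Q)\le C\log L$.
\end{lemma}
\begin{proof}
Let $\Omega'=\sum_i\sqrt{\lambda_i}\,e_i\otimes f_i$ be the Schmidt decomposition with respect to $P$ and $P^c$. Put $S=S_{\Omega'}(P)+1$. By \eqref{eq:hyp}, \eqref{eq:close} and (E2), $S\le CL^\alpha$.

By Markov's inequality, the $\lambda_i$ with $\lambda_i\ge e^{-2S}$ have total weight at least $1/2$. Group them according to the value of $\lfloor-\log\lambda_i\rfloor$. One group, with index set $J$, has weight $\mu\ge1/(6S)$. Its cardinality $D$ is at most $e^{2S}$, and $\lambda_i\le e\mu/D$ for $i\in J$. Introduce two auxiliary systems $V,V'$ with orthonormal bases $(|i\rangle)_{i\in J}$, and define unit vectors on $PV$, on $P^cV'$ and on $VV'$ by
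\[
\phi=\frac1{\sqrt D}\sum_{i\in J}e_i\otimes|i\rangle,\qquad
\phi'=\frac1{\sqrt D}\sum_{i\in J}f_i\otimes|i\rangle,\qquad
\chi=\sum_{i\in J}\sqrt{\frac{\lambda_i}\mu}\,|i\rangle\otimes|i\rangle.
\]
Then $S_\chi(V)\ge\log D-1$ and $P_{\Omega'}(\phi\otimes\phi')=(\sqrt\mu/D)\,\Omega'\otimes\chi$.

Choose $K$ as in Lemma~\ref{lem:factor} with $\|K-e^{-t_*E_0}P_{\Omega'}\|\le2e^{-\gamma_0t_*/2}$, and let $\psi=K(\phi\otimes\phi')$. We have $t_*E_0\le L^{-8}$ and $\sqrt\mu/D\ge e^{-CL^\alpha}$. Moreover $t_*/L^\alpha\to\infty$, because $2\beta>\alpha$. So for large $L$ the unit vector $\hat\psi=\psi/\|\psi\|$ satisfies
\begin{equation}\label{eq:psi}
\|\hat\psi-\Omega'\otimes\chi\|\le L^{-3},\qquad\|\psi\|^2\ge\frac\mu{4D^2}.
\end{equation}

On the other hand, \eqref{eq:factor} and the Cauchy--Schwarz inequality give
\[
|\psi\rangle\langle\psi|\le4\,\mb E\big[mm'\,B\big(A|\phi\rangle\langle\phi|A^*\otimes A'|\phi'\rangle\langle\phi'|A'^*\big)B^*\big].
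\]
Take the partial trace over $Y$. Since $B$ is a contraction on $Y$, we have $\tr_Y(B\rho B^*)\le\tr_Y\rho$ for $\rho\ge0$. By the independence of $\xi$ and $\xi'$, it follows that
\[
\tr_Y|\psi\rangle\langle\psi|\le16\,\sigma_{XV}\otimes\sigma_{QV'}
\]
for positive operators $\sigma_{XV}$, $\sigma_{QV'}$ of trace at most one. Thus $I_{\hat\psi}(XV:QV')\le\log(64D^2/\mu)$ by (E3). The logarithm of the dimension of $XV$ is at most $CL^2$, so \eqref{eq:psi} and (E2) yield
\[
I_{\Omega'}(X:Q)+2S_\chi(V)\le2\log D+\log(1/\mu)+C.
\]
The terms $2\log D$ cancel, leaving $I_{\Omega'}(X:Q)\le\log S+C$. We return to $\Omega$ by \eqref{eq:close} and (E2).
\end{proof}

\begin{proposition}\label{prop:collar}
For every $\alpha>1$ we have $s(L)\le C_\alpha L^\alpha$. For every $\beta>1/2$, every $L\ge2$, every rectangle $X$ with sides at most $L$ and every integer $w\ge L^\beta$,
\[
I\big(X:(X^{+w})^c\big)\le C_\beta\log L.
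\]
\end{proposition}
\begin{proof}
Mutual information decreases when the collar is widened, and bounded values of $L$ only affect the constants. So Lemma~\ref{lem:collar} gives the second statement whenever \eqref{eq:hyp} holds. It remains to prove the first.

Fix $\beta\in(\alpha_0/2,1)$, and suppose that $s(L)\le CL^\alpha$ for some $\alpha\in(1,\alpha_0]$. Let $w=\lceil L^\beta\rceil$. The collar $X^{+w}\setminus X$ is a disjoint union of at most $CL/w$ rectangles with sides at most $w$. Hence
\[
S(X)\le S(X)+S(X^{+w})=I\big(X:(X^{+w})^c\big)+S(X^{+w}\setminus X)\le CL^{1+\beta(\alpha-1)}.
\]
Starting from Proposition~\ref{prop:subvolume}, we can therefore multiply $\alpha-1$ by $\beta$ any finite number of times.
\end{proof}

\section{Haag duality}\label{sec:haag}
\subsection{Cones}
For $a\in\mb R^2$ and $\theta=(\theta_1,\theta_2)$ with $0<\theta_2-\theta_1<2\pi$, the \emph{cone} with apex $a$ is
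\[
\Lambda(a;\theta)=\{a+t(\cos\vartheta,\sin\vartheta):t>0,\ \theta_1<\vartheta<\theta_2\}.
\]
Its axis is $(\theta_1+\theta_2)/2$ and its opening angle is $\theta_2-\theta_1$. The widened cone $\Lambda_\eps$ has the same apex and the directions $(\theta_1-\eps,\theta_2+\eps)$. When a subset of the plane is used as a region, we mean the set of lattice sites in it. We first extend the entropy bound to regions with slanted sides.

\begin{lemma}\label{lem:polygon}
Let $E$ be a Boolean combination of $k$ half-planes that is contained in a square of side $\ell\ge1$. Then $S(E)\le C_k\ell^{6/5}$.
\end{lemma}
\begin{proof}
Enclose the sites of $E$ in a lattice square of side $2^m\le C\ell$, subdivide it dyadically, and partition $E$ into maximal dyadic squares. If one of these has side $2^j<2^m$, the convex hull of its parent meets one of the $k$ boundary lines. So there are at most $Ck2^{m-j}$ squares of side $2^j$. Subadditivity and Proposition~\ref{prop:collar} give $S(E)\le Ck\sum_{j\le m}2^{m-j}2^{6j/5}$.
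\end{proof}

The next lemma says that the entanglement bootstrap axiom A1 of~\cite{SKK} holds up to $o(L)$, on average over a family of concentric frames. Fix $a\in\mb R^2$, let $L$ be large, and put
\[
w=\lceil(4L)^{2/3}\rceil,\qquad n=\lceil L^{1/4}\rceil,\qquad R_i=L+iw\quad(0\le i\le n).
\]
Let $W_i=a+[-R_i,R_i]^2$ and $Y_i=W_i\setminus W_{i-1}$. As $nw=o(L)$, each $W_i$ has at most $4L$ sites along each side. Given directions $\psi=(\psi_1,\psi_2)$, set
\[
A_i=Y_i\cap\Lambda(a;\psi),\qquad B_i=Y_i\setminus A_i,\qquad D_i(\psi)=S(W_{i-1}|A_i)+S(W_{i-1}|B_i).
\]

\begin{lemma}\label{lem:frames}
We have $\sum_{i=1}^nD_i(\psi)\le CL^{6/5}$, uniformly in $\psi$.
\end{lemma}
\begin{proof}
From $S(A_i)+S(B_i)\ge S(Y_i)$ and purity we get
\[
D_i(\psi)\le I(A_i:B_i|W_{i-1})+I(W_{i-1}:W_i^c).
\]
The last term is at most $C\log L$ by Proposition~\ref{prop:collar}. Since $W_{i-1}$ is the union of $W_0$ and all $A_j,B_j$ with $j<i$, the chain rule and (E1) give
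\[
\sum_{i=1}^nI(A_i:B_i|W_{i-1})\le I(A_1\cdots A_n:B_1\cdots B_n|W_0)\le2S(A_1\cdots A_n).
\]
The region $A_1\cdots A_n=\Lambda(a;\psi)\cap(W_n\setminus W_0)$ is covered by Lemma~\ref{lem:polygon}.
\end{proof}

\subsection{Haag duality for cones}
For a region $\Lambda$ and a finite set $X$ define
\[
\Delta_X(\Lambda)=\inf_{W}\Big[S\big(X\,\big|\,(W\cap\Lambda)\setminus X\big)+S\big(X\,\big|\,(W\cap\Lambda^c)\setminus X\big)\Big],
\]
where $W$ runs over the finite sets containing $X$. By (E1), $\Delta_X(\Lambda)\ge0$. The following is one direction of the criterion of Liu and van Luijk~\cite{LvL}.

\begin{lemma}\label{lem:criterion}
If $\Delta_X(\Lambda)=0$ for all $X$ in an increasing sequence of finite sets with union $\Gamma$, then $\mc R_{\Lambda^c}'=\mc R_\Lambda$.
\end{lemma}
\begin{proof}
Let $T\in\mc R_{\Lambda^c}'$, let $X$ be a member of the sequence, and let $\eps>0$. Choose $W$ for which the bracket above is less than $\eps$, and write $E=(W\cap\Lambda)\setminus X$. By purity the bracket equals $I(X:W^c|E)$. Let $\Phi$ be the channel from $E$ to $EW^c$ provided by (E4).

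As $T$ commutes with $\mc A(W\setminus\Lambda)$, it acts on $\mc H_{X\cap\Lambda}\otimes\mc H_E\otimes\mc H_{W^c}$. Hence $T'=(\mathrm{id}\otimes\Phi^*)(T)$ belongs to $\mc A(W\cap\Lambda)$, and $\|T'\|\le\|T\|$. For $A,B\in\mc A(X)$ we have $A^*T'B=(\mathrm{id}\otimes\Phi^*)(A^*TB)$, so that
\[
|\langle A\Omega,(T-T')B\Omega\rangle|\le2\sqrt\eps\,\|A\|\|B\|\|T\|.
\]
Letting $X$ increase and $\eps\to0$, we see that $T$ is a weak limit of elements of $\mc A(\Lambda)$.
\end{proof}

We now use translation invariance.

\begin{lemma}\label{lem:ae}
Suppose that $\omega$ is periodic. Let $a\in\mb R^2$, and let $X$ be a finite set of sites that contains $a$ if $a\in\Gamma$. Then $f(\theta)=\Delta_X(\Lambda(a;\theta))$ vanishes for Lebesgue almost every $\theta$.
\end{lemma}
\begin{proof}
The function $f$ is Borel, being an infimum of countably many Borel functions. If the two boundary rays contain no site other than $a$, then $f(\theta_1,\theta_2)=f(\theta_2,\theta_1+2\pi)$. It therefore suffices to show that every $\varphi=(\varphi_1,\varphi_2)$ with $0<\varphi_2-\varphi_1<\pi$ has a neighbourhood on which the integral of $f$ is zero. Constants in this proof may also depend on $\varphi$, $a$, $X$ and the period.

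Let $U_k=\varphi+[-k\rho,k\rho]^2$, with $\rho>0$ so small that $0<\theta_2-\theta_1<\pi$ on $U_3$. Choose a period $v$ of $\omega$ such that, for all $\theta\in U_3$,
\begin{equation}\label{eq:v}
(X\cup\{a\})+v\subset\Lambda(a;\theta),\qquad(X-v)\cap\big(\Lambda(a;\theta)\cup X\big)=\emptyset.
\end{equation}
Any sufficiently large multiple of a period whose direction lies in the interval $(\varphi_1+3\rho,\varphi_2-3\rho)$ will do.

For a point $y$ near the origin and an angle $\vartheta$, let $\Theta_y(\vartheta)$ be the direction from $y$ to the point of $\partial[-1,1]^2$ that is seen from the origin in direction $\vartheta$. The map $\Theta_y$ is a piecewise smooth homeomorphism. As $y\to0$ it tends uniformly to the identity, and its derivative tends uniformly to $1$. Fix $\eps\le1/4$ such that for $|y|\le\eps$ it moves angles by at most $\rho$ and has derivative at most $2$. Letting it act on both coordinates, we have $U_1\subset\Theta_y(U_2)\subset U_3$, and so
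\begin{equation}\label{eq:jacobian}
\int_{U_2}f(\Theta_y\psi)\,d\psi\ge\frac14\int_{U_1}f.
\end{equation}
Take $L$ large, use the notation of Lemma~\ref{lem:frames}, and let $J=\lfloor\eps L/|v|\rfloor$. We claim that for $1\le i\le n$ and $\psi\in U_2$,
\begin{equation}\label{eq:claim}
\sum_{j=1}^Jf\big(\Theta_{-jv/R_i}\psi\big)\le D_i(\psi)+Cw^{6/5}.
\end{equation}

Let $p$ and $q$ be the points where the boundary rays of $\Lambda(a;\psi)$ meet the boundary of the square $W_i$. For $1\le j\le J$ put
\[
a_j=a-jv,\qquad X_j=X-jv,\qquad\Lambda_j=\Lambda\big(a_j;\Theta_{-jv/R_i}\psi\big).
\]
The boundary rays of $\Lambda_j$ pass through $p$ and $q$. For large $L$ all $X_j$ lie in $W_0$. By periodicity, the $j$-th term in \eqref{eq:claim} equals $\Delta_{X_j}(\Lambda_j)$.

The set $\Lambda_j\cap W_i$ is the union of the segments $(a_j,y]$, where $y$ runs over the open counterclockwise arc of $\partial W_i$ from $p$ to $q$. This arc does not depend on $j$. The cone $\Lambda_{j+1}$ is convex and contains $a_j$ by \eqref{eq:v}, so $\Lambda_j\cap W_i\subset\Lambda_{j+1}$. Define sets of sites
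\[
E_j^-=(\Lambda_j\cap W_i)\setminus X_j,\qquad E_j^+=E_j^-\cup X_j.
\]
By \eqref{eq:v}, $X_j\subset\Lambda_{j+1}$ and $X_{j+1}$ is disjoint from $\Lambda_j\cup X_j$. Therefore $E_j^+\subset E_{j+1}^-$.

For $E\subset W_i$ let $F(E)=S(E)-S(W_i\setminus E)$. If $E\subset E'\subset W_i$, then
\[
F(E')-F(E)=S(E'\setminus E\,|\,E)+S(E'\setminus E\,|\,W_i\setminus E'),
\]
which lies between $0$ and $2S(E'\setminus E)$ by (E1). In particular $F$ is increasing, and $\Delta_{X_j}(\Lambda_j)\le F(E_j^+)-F(E_j^-)$. So the left hand side of \eqref{eq:claim} is at most $F(E_J^+)-F(E_1^-)$.

Let $O$ be the set of sites of $Y_i$ within distance $2w$ of $p$ or $q$. We check that each $\Lambda_j$ agrees with $\Lambda(a;\psi)$ on $Y_i\setminus O$. Move the apex along the segment from $a$ to $a_j$, keeping $p$ and $q$ on the boundary rays. A site $y\in Y_i$ can enter or leave the cone only when it lies on the segment from the current apex $a'$ to $p$ or to $q$, say $y=(1-t)p+ta'$. Since $|a'-a|\le R_i/4$, we then have $R_i-w<|y-a|\le R_i-\frac34tR_i$. This gives $|y-p|\le\frac54tR_i\le2w$, so $y\in O$.

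It follows that $A_i\setminus O\subset E_1^-$ and $E_J^+\subset W_{i-1}\cup A_i\cup O$. Hence
\[
F(E_J^+)-F(E_1^-)\le F(W_{i-1}\cup A_i)-F(A_i)+2S(O\cap A_i)+2S(O\cap B_i).
\]
The first difference on the right is $D_i(\psi)$. Each of $O\cap A_i$ and $O\cap B_i$ is a disjoint union of two sets to which Lemma~\ref{lem:polygon} applies with $\ell=4w$. This proves \eqref{eq:claim}.

Finally, sum \eqref{eq:claim} over $i$ and integrate over $\psi\in U_2$. By \eqref{eq:jacobian} and Lemma~\ref{lem:frames},
\[
\int_{U_1}f\le C\,\frac{L^{6/5}+nw^{6/5}}{nJ}\le CL^{-1/20}.
\]
The left hand side does not depend on $L$, so it is zero.
\end{proof}

We can now prove the main result. The implication from (i) to (ii) is due to~\cite{Almost}; we include a short argument.

\begin{theorem}\label{thm:main}
Let $\omega$ be a periodic gapped ground state of a uniformly bounded finite range interaction on $\mb Z^2$. In its GNS representation the following hold.
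\begin{enumerate}[(i)]
\item For every cone $\Lambda$ and every $\eps>0$ for which $\Lambda_\eps$ is a cone,
\[
\pi(\mc A(\Lambda^c))'\subset\pi(\mc A(\Lambda_\eps))''.
\]
That is, $\omega$ satisfies approximate Haag duality.
\item For every apex and every axis, all but countably many cones $\Lambda$ with that apex and axis satisfy
\[
\pi(\mc A(\Lambda^c))'=\pi(\mc A(\Lambda))''.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Fix the apex $a$. Apply Lemma~\ref{lem:ae} to an increasing sequence of finite sets with union $\Gamma$. By Lemma~\ref{lem:criterion}, Haag duality holds for $\Lambda(a;\theta)$ for almost every $\theta$. In particular, it holds for some cone $\hat\Lambda$ with $\Lambda\subset\hat\Lambda\subset\Lambda_\eps$. Then
\[
\mc R_{\Lambda^c}'\subset\mc R_{\hat\Lambda^c}'=\mc R_{\hat\Lambda}\subset\mc R_{\Lambda_\eps},
\]
which is (i).

For (ii), let $\Lambda^t$ be the cone with the given apex and axis and with opening angle $t$. Put $\mc M_t=\mc R_{\Lambda^t}$ and $\mc N_t=\mc R_{(\Lambda^t)^c}'$. By (i), $\mc M_t\subset\mc N_t\subset\mc M_s$ for $t<s$. As $\mc H$ is separable, the weak operator topology on the unit ball of $\mc B(\mc H)$ has a countable base. If $\mc M_t\ne\mc N_t$, choose a basic open set $O_t$ that meets $\mc N_t$ but not $\mc M_t$. It meets $\mc M_s$ for every $s>t$. Hence different exceptional values of $t$ receive different sets $O_t$, and there are only countably many of them.
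\end{proof}

\section{Sector theory}
A representation of $\mc A$ on $\mc H$ satisfies the \emph{superselection criterion} if, for every cone $\Lambda$, its restriction to $\mc A(\Lambda^c)$ is unitarily equivalent to that of $\pi$. Ogata~\cite{Ogata} proved that for a pure gapped ground state of a uniformly bounded finite range interaction with approximate Haag duality, these representations give rise to a braided $C^*$-tensor category. She also proved that approximate Haag duality, and the category up to equivalence, are preserved by approximately factorisable automorphisms, such as those that connect states in one gapped phase. Theorem~\ref{thm:main} removes the duality hypothesis for periodic states.

\begin{corollary}
The superselection sectors of a periodic gapped ground state on $\mb Z^2$ form a braided $C^*$-tensor category. Every state obtained from such a ground state by an approximately factorisable automorphism satisfies approximate Haag duality.
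\end{corollary}

\section{Exceptional cones and open questions}
The two restrictions in Theorem~\ref{thm:main} are both necessary. The single anyon states of~\cite{WW} violate (i), so a gap alone is not enough. The cluster state is a translation invariant gapped ground state for which Haag duality fails precisely when a boundary ray has slope $\pm1$~\cite[Section 3.1]{Almost}. So in this state every axis has exceptional opening angles, and ``all but countably many'' in (ii) cannot be replaced by ``all''.

For the same reason, the theorem does not decide Haag duality for a prescribed cone. It applies to the quantum double model for every finite group, after assigning two edges to each site, but for that model the results of~\cite{FN,OPR} also treat prescribed cones. We do not know whether an exceptional cone of a periodic gapped ground state must have a boundary ray of rational slope. Nor do we know whether the approximate split property, established for abelian quantum double models in~\cite{FN}, holds in the present generality. Proposition~\ref{prop:collar} controls the mutual information of bounded regions only, whereas the split property concerns two infinite cones.

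\end{document}
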